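\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Multiplicity and genus in arbitrary metrics]{Multiplicity and genus of min-max minimal surfaces in arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for every Riemannian metric the Simon--Smith width of a Heegaard splitting is attained by a min-max minimal surface whose orientable components have multiplicity one, and which has at most one non-orientable component, of multiplicity two. The genus bound follows in the sharp form announced by Pitts and Rubinstein.
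\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected oriented Riemannian $3$-manifold and let $H\subset M$ be a Heegaard surface of genus $g$. The min-max method of Simon--Smith \cite{SS} produces from $H$ an embedded minimal surface with integer multiplicities. This paper determines which multiplicities are really needed, with no assumption on the metric or on the splitting.

We write $|\Sigma|$ for the area of a surface or the mass of a varifold, and $T_\epsilon(\Gamma)$ for the $\epsilon$-neighborhood of $\Gamma$. Fix a foliation $\{H_t\}_{0<t<1}$ by surfaces isotopic to $H$ which collapse, with area tending to zero, onto spines $H_0$ and $H_1$ of the two handlebodies. A \emph{sweepout} is a family $\gamma(t)=\phi(t,H_t)$, where $\phi\in C^\infty([0,1]\times M,M)$ and $\phi(t,\cdot)\in\mathrm{Diff}_0M$. The \emph{width} is
\begin{equation}
W=\inf_\gamma\sup_t|\gamma(t)|>0.
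\end{equation}
Sweepouts $\gamma_j$ with $\sup_t|\gamma_j(t)|\to W$ form a \emph{minimizing sequence}, and slices $\gamma_j(t_j)$ whose areas tend to $W$ then form a \emph{min-max sequence}.

Our starting point is the following theorem. Existence and regularity are due to Simon--Smith (see \cite{CD}). The description of the convergence and the genus bound are due to Ketover \cite{K}, after a bound without multiplicities by De Lellis--Pellandini \cite{DP}. The almost minimizing property is recalled in Section \ref{regularity}.

\begin{thm}[\cite{SS,CD,DP,K}]\label{known}
Some min-max sequence is almost minimizing in small annuli and has a stationary limit. Any sequence $\Sigma_j$ of surfaces isotopic to $H$ with these two properties converges to $\sum_{i=1}^k n_i\Gamma_i$, where the $\Gamma_i$ are disjoint connected closed embedded minimal surfaces and the $n_i$ are positive integers, even when $\Gamma_i$ is non-orientable.

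Moreover, a subsequence \emph{degenerates by neck-pinches}: for small $\epsilon$ and large $j$, finitely many neck-pinch surgeries in $T_\epsilon(\cup\Gamma_i)$ and the removal of some components turn $\Sigma_j$ into a surface in $T_\epsilon(\cup\Gamma_i)$ isotopic to the union of $n_i$ parallel copies of each orientable $\Gamma_i$ and $n_i/2$ parallel copies of $\partial T_\epsilon(\Gamma_i)$ for each non-orientable $\Gamma_i$. Consequently
\begin{equation}\label{ketover}
\sum_{i\in O}n_ig(\Gamma_i)+\frac12\sum_{i\in N}n_i(g(\Gamma_i)-1)\le g.
\end{equation}
Here $O$ and $N$ index the orientable and the non-orientable components, and the genus of a non-orientable surface is its number of cross-caps.
\end{thm}

Theorem \ref{known} leaves two questions. The first concerns the multiplicities. Inequality \eqref{ketover} does not restrict them at all for spheres and projective planes. In the Allen--Cahn and Almgren--Pitts theories multiplicity one holds for generic metrics \cite{CM,Z}. In the Simon--Smith theory, Wang--Zhou \cite{WZ1} proved that unstable orientable components can be taken with multiplicity one and that non-orientable components can be taken with stable double cover; for positive Ricci curvature see also \cite{KMN}. Ketover--Liokumovich--Song \cite{KLS} showed how to cancel sheets near a strictly stable boundary, and they record the multiplicity of stable components as an open question.

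The second question concerns the genus. The bound announced by Pitts--Rubinstein \cite{PR} is stronger than \eqref{ketover}:
\begin{equation}\label{pr}
\sum_{i\in O}n_ig(\Gamma_i)+\frac12\sum_{i\in N}n_ig(\Gamma_i)\le g.
\end{equation}
It is false for general almost minimizing sequences \cite[Section 10]{DP}, so a proof has to use the sweepouts themselves.

Our main result answers both questions for Heegaard sweepouts.

\begin{thm}[Multiplicity and Genus in an Arbitrary Metric]\label{main}
Let $H$ be a Heegaard surface of genus $g$ in a closed oriented $3$-manifold with any smooth Riemannian metric. Some min-max sequence converges to $\sum_{i=1}^kn_i\Gamma_i$ and degenerates by neck-pinches, where the $\Gamma_i$ are disjoint connected closed embedded minimal surfaces and one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item Every $\Gamma_i$ is orientable and every $n_i$ equals $1$.
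\item $\Gamma_1$ is non-orientable, $n_1=2$, and the lowest Jacobi eigenvalue of the orientable double cover of $\Gamma_1$ is zero. For $i\ge2$, $\Gamma_i$ is orientable and stable, and $n_i=1$.
\end{enumerate}
In both cases the Pitts--Rubinstein bound \eqref{pr} holds; it now reads
\begin{equation}\label{genus}
\sum_{i=1}^k g(\Gamma_i)\le g.
\end{equation}
\end{thm}

\begin{rmk}
Alternative (i) holds for \emph{every} metric if $M$ contains no closed non-orientable surface. For example, the width of any Riemannian three-sphere, swept out by two-spheres, is the total area of disjoint embedded minimal spheres, each counted once.
\end{rmk}

\begin{rmk}
Alternative (ii) cannot be removed. Wang--Zhou \cite{WZ2} constructed metrics on $\mathbb{RP}^3$ whose Almgren--Pitts width is realized only by a projective plane with multiplicity two. The level spheres of these metrics, with a thin tube that is opened next to the projective plane, show that the Heegaard torus has the same width. Equality holds there in \eqref{genus}. The same paper gives metrics on $\mathbb S^3$ whose two-parameter width is realized only by a sphere with multiplicity two. So for arbitrary metrics the theorem is special to one parameter.
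\end{rmk}

\begin{rmk}
The theorem concerns a suitable min-max sequence, since in a long product $\mathbb S^2\times\mathbb S^1$ a doubled slice is also a min-max limit. We make no claim about the Morse index in case (i).
\end{rmk}

The proof has two parts. The first shows that surplus sheets of a Heegaard surface can be cancelled at an arbitrarily small cost in area, and that the outcome is canonical. Sliding thin tubes and opening necks in this way goes back to \cite{KLS}. To treat all splittings we use Scharlemann's strong Haken theorem \cite{Sc} and the uniqueness theorem of Freedman--Scharlemann \cite{FS}. In a degenerate metric even a small cost may be too much. The second part shows that when this happens the sweepout can be replaced, at no cost, by a motion of graphs. Holding one graph still while the others move then brings two sheets together below the level $W$, where they cancel for free.

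Section \ref{reduction} states the result of the first part, the Reduction Lemma. Section \ref{regularity} recalls the regularity theory and selects a minimizing sequence. The Reduction Lemma is proved in Section \ref{proofreduction}. Section \ref{trapped} studies the surfaces that cannot pay for their reduction, and Section \ref{last} proves Theorem \ref{main}.

\section{Cancelling Sheets and the Reduction Lemma}\label{reduction}
Let $F\subset M$ be a closed embedded surface, possibly disconnected or empty. Its \emph{regions} are the closures of the components of $M\setminus F$. We call $F$ \emph{colored} if its regions are colored black and white so that the two sides of each component differ. Color $H$. Let $\cS$ be the space of colored surfaces isotopic to $H$, with the smooth topology, and let $\cS_{<c}$ consist of those with area less than $c$.

A \emph{splitting} of a region $N$ is an isotopy class of decompositions of $N$ into a handlebody and a compression body with negative boundary $\partial N$. Spheres are allowed in $\partial N$. The compression body is a regular neighborhood of $\partial N\cup G$ for some graph $G$, and the exterior of $G$ in $N$ is a copy of the handlebody.

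\begin{defn}
A \emph{marking} of a colored surface $F$ is a choice of splitting for each region, up to moving stabilizations from one region to another. Choose graphs describing the splittings, with distinct endpoints on $F$, and reverse the color in a regular neighborhood of each graph. The resulting colored surface is a \emph{tubing} of $F$.
\end{defn}

A tubing is the amalgamation of the splittings in the sense of Schultens \cite{Su}. As the neighborhoods shrink, the tubings converge to $F$ as varifolds. A statement about \emph{thin tubings} refers to any choice of graphs and to all sufficiently small neighborhoods. A surface in $\cS$ is marked by empty graphs, and every marked surface below has its tubings in $\cS$.

For a closed embedded surface $\Gamma$ put
\[
\cN(\Gamma,\rho,\eta)=\{\Sigma\in\cS_{<W+1}:\ |\Sigma\setminus T_\rho(\Gamma)|<\eta\}.
\]

\begin{prop}[Reduction Lemma]\label{red}
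Let $\Gamma\neq\emptyset$ be a closed embedded surface, not necessarily connected, orientable or minimal, and let $\epsilon>0$. For each sufficiently small $\rho>0$ there is $\eta>0$ with the following property. To every $\Sigma\in\cN(\Gamma,\rho,\eta)$ one can assign a marked surface $F$, which is a union of orientable components of $\Gamma$, so that:
\begin{enumerate}
\item $F$ and its marking are locally constant in $\Sigma$;
\item $\Sigma$ is joined to the thin tubings of $F$ by paths in $\cS_{<|\Sigma|+\epsilon}$ along which the area outside $T_{2\rho}(\Gamma)$ is less than $\epsilon$.
\end{enumerate}
\end{prop}

We call $F$ the \emph{reduction} of $\Sigma$. It has multiplicity one, however many sheets $\Sigma$ has. The next example, which is only motivation, explains why the $\epsilon$ matters.

\begin{example}
Consider a metric $dt^2+a(t)g_\Gamma$ on $\Gamma\times(-1,1)$, where $g_\Gamma$ has unit area. Two slices have total area $a(t_1)+a(t_2)$. Opening a neck between slices at distance $h$ costs area of order $h^2/|\log h|$ (cf.\ \cite{KMN}). If $a-a(0)$ vanishes to infinite order at $0$ and oscillates, there are pairs of stable slices arbitrarily close to $2\Gamma$ whose area is below $2|\Gamma|$ by far less than this cost.
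\end{example}

\section{Regularity Theory}\label{regularity}
\subsection{Preliminary lemmas and notation}
We denote the usual metric on varifolds by $\bF$. A surface is \emph{$\epsilon$-almost minimizing} in an open set $U$ if no isotopy supported in $U$ lowers its area by $\epsilon$ without raising it by more than $\epsilon/8$ on the way. A sequence $\Sigma_j$ is \emph{almost minimizing in small annuli} if there are $\epsilon_j\to0$ and radii $r(x)>0$ such that, in each annulus centered at $x$ of outer radius at most $r(x)$, $\Sigma_j$ is $\epsilon_j$-almost minimizing for large $j$.

\begin{lemma}[{\cite[Lemma 7.4]{CD}}, based on \cite{MSY}]\label{msy}
Fix $\theta>0$ and an open set $U$. Minimize the area of a surface over the isotopies supported in $U$ which never raise it by more than $\theta$. In $U$, any varifold limit of a minimizing sequence is a smooth embedded stable minimal surface with integer multiplicities.
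\end{lemma}

We also use the following three facts.
\begin{itemize}
\item Two-sided stable minimal surfaces satisfy Schoen's interior curvature estimate \cite{S}, with constants depending only on a bound for the ambient sectional curvature \cite{RST}.
\item Varifold limits of closed embedded minimal surfaces with bounded area and genus are smooth embedded minimal surfaces with integer multiplicities \cite{CS,W1}.
\item A varifold which minimizes area to first order in a domain with strictly mean convex boundary has support disjoint from that boundary \cite{W2}.
\end{itemize}

Let $\Gamma$ be a connected closed embedded minimal surface. Let $\hat\Gamma$ be $\Gamma$ with a choice of unit normal if $\Gamma$ is orientable, and the double cover of unit normals otherwise. A \emph{sheet} over $\Gamma$ is a smooth function $u$ on $\hat\Gamma$, small in $C^1$, which we identify with its normal graph. Its area $A(u)$ satisfies
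\begin{equation}\label{hess}
A''(u)[\varphi,\varphi]=Q(\varphi)+O(\|u\|_{C^1})\|\varphi\|^2_{H^1},
\end{equation}
where $Q$ is the index form of $\hat\Gamma$. In the non-orientable case, with deck transformation $\iota$, the sheet $u^*=-u\circ\iota$ has the same graph as $u$.

A \emph{stack} over $V=\sum n_i\Gamma_i$ consists of $n_i$ sheets over each orientable $\Gamma_i$ and $n_i/2$ sheets over each non-orientable one. Its area, also written $A$, is the sum of their areas. Over a small disk in $\Gamma_i$ it gives $n_i$ graphs, and the stack is \emph{embedded} if these are always disjoint. We then label the sheets over $\Gamma_i$ so that $u_1<u_2<\cdots$, with $u_1^*<u_1$ in the non-orientable case.

\subsection{Choice of a minimizing sequence}
Let $K_0$ be the set of stationary limits of min-max sequences that are almost minimizing in small annuli, and let $K$ be its closure. The next lemma is a localized form of the Almgren--Pitts argument in \cite[Section 5]{CD}.

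\begin{lemma}\label{tight}
There is a minimizing sequence whose min-max sequences accumulate only on $K$.
\end{lemma}
\begin{proof}
Start with a minimizing sequence $\gamma_j$ whose min-max limits are all stationary \cite[Proposition 4.1]{CD}. Call two open sets an \emph{$r$-pair} if their diameters are at most $r$ and their distance exceeds the smaller diameter. Given two such pairs, the smallest of the four sets is at positive distance from a member of the other pair.

Suppose $\epsilon_j\to0$ and $\Sigma_j$ is $\epsilon_j$-almost minimizing in a member of every $r$-pair. Then a subsequence is almost minimizing in small annuli. Indeed, if the property fails along a subsequence in balls $B_{s_j}(x)$ with $s_j\to0$, it holds in $B_{r/2}(x)\setminus\overline{B_{4s_j}(x)}$. This takes care of all centers in $B_{r/2}(x)$, so finitely many extractions suffice.

Arguing by contradiction, we therefore find $r_j\to0$ and a continuous increasing function $0<e(r)\le r$ as follows. Whenever
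\begin{equation}\label{times}
r:=\bF(\gamma_j(t),K)\ge r_j\quad\text{and}\quad|\gamma_j(t)|\ge W-e(r),
\end{equation}
there is an $r$-pair in neither member of which $\gamma_j(t)$ is $e(r)$-almost minimizing. At nearby times the two isotopies still lower area by $3e/4$ and raise it by at most $e/4$.

Cover the compact set of times \eqref{times} by finitely many such short intervals. Passing along them, switch on the next isotopy completely before switching off the previous one. By the first paragraph we can keep consecutive supports disjoint, changing between the two members of a pair when necessary. The area drops by at least $e/2$ at the times \eqref{times}, and rises by at most $e/4$ elsewhere.

The new sweepouts are thus a minimizing sequence, and $r\to0$ along any of their min-max sequences. A new slice differs from the old one only in two sets of diameter $O(r)$. Since members of $K$ have mass $W$ and no atoms, the old and new slices have the same limit.
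\end{proof}

\section{Proof of the Reduction Lemma: Proposition \ref{red}}\label{proofreduction}
\subsection{Strategy}
We first explain how a marking is carried along when a surface is compressed or some of its components are erased. We then show that inside a tubular neighborhood of $\Gamma$ all ways of simplifying a marked surface give the same result, which yields item (1). For item (2) we exhibit one way of simplifying that controls the area.

\subsection{Operations on marked surfaces}
We use the following theorems about a compact connected orientable $3$-manifold $N$.
\begin{enumerate}[label=(H\arabic*)]
\item \cite{Sc} A Heegaard surface of $N$ can be isotoped to be \emph{aligned} with any finite set of disjoint properly embedded disks and spheres: it meets each of them in at most one circle, and the annuli cut off are vertical. In particular, the graph of a splitting can be chosen disjoint from given disjoint disks.
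\item \cite{FS} Two properly isotopic essential disks aligned with a Heegaard surface are related by isotopies through aligned disks, passages of a stabilization through the disk, and eyeglass twists. An eyeglass twist is a diffeomorphism isotopic to the identity which preserves the Heegaard surface.
\item \cite[Sections 1 and 2]{HW} If $\partial N$ contains no spheres, an orientation preserving diffeomorphism inducing an inner automorphism of $\pi_1N$ is isotopic to a product of twists about spheres and disks.
\item Heegaard splittings of orientable $I$-bundles over closed surfaces are standard. One that separates two boundary components is a level surface, stabilized some number of times. Any other is the splitting whose graph is a single fiber, stabilized some number of times. See \cite{ST} for products, \cite{H} for twisted bundles, and \cite{Wa1,BO} for the bases $\mathbb S^2$ and $\mathbb{RP}^2$.
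\end{enumerate}

\emph{Compressing.} Let $F$ be marked and let $D$ be a properly embedded disk in a region $N$. Its boundary may be inessential. By (H1), choose the graph of $N$ disjoint from $D$, and keep the ends of the other graphs off $\partial D$. Compress $F$ along $D$, keep all the graphs, and add the arc dual to $D$. This marks the compressed surface and does not change the isotopy class of the tubing.

\begin{lemma}\label{compress}
The new marking depends only on the old marking and on $D$. Compressions along disjoint disks commute.
\end{lemma}
\begin{proof}
Stabilizations can be kept in a small ball away from $D$. In the region that gains a $2$-handle the handlebody is unchanged. So we need only compare the splittings of $N$ cut along $D$ that come from two choices of graph.

If $D$ is boundary parallel, the splitting of the ball it cuts off is standard \cite{Wa1}, and moving its stabilizations to the other piece recovers the original splitting. Otherwise, by (H2), the two results differ by moving stabilizations and by a diffeomorphism $f$ of $N$ which is isotopic to the identity and preserves $D$.

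Cap off the boundary spheres of the pieces; this does not affect the set of splittings. The fundamental groups of the pieces are free factors of $\pi_1N$. If $f$ exchanges two pieces, both are therefore simply connected, and their splittings are determined by genus \cite{Wa1}. Otherwise $f$ induces an inner automorphism on each piece, because a non-trivial free factor is its own normalizer. By (H3) it is a product of twists. A twist about an aligned sphere or disk preserves the Heegaard surface, so by (H1) $f$ preserves each splitting.

For the last assertion choose graphs disjoint from both disks.
\end{proof}

\emph{Erasing.} Suppose $F=F'\sqcup F''$, and $F'$ has a coloring which agrees with that of $F$ near $F'$. Let $P$ be the union of the regions of $F$ on which the colorings differ, so that $\partial P=F''$. In a region $N$ of $F'$, join the handlebodies of the regions outside $P$ by neighborhoods of the graphs in $P$. The result is a handlebody. Its complement is built from a collar of $\partial N$, the handlebodies in $P$, and neighborhoods of the graphs outside $P$, so it is a compression body. This marks $F'$, and we say that $F''$ has been \emph{erased}. If $P$ is a single region we say that $P$ has been \emph{absorbed}.

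The new Heegaard surface of $N$ is the one obtained by tubing along the graphs inside $N$. This gives three properties:
\begin{enumerate}[label=(E\arabic*)]
\item the result is unchanged if $F''$ is first isotoped or compressed in the complement of $F'$;
\item erasing may be done in stages;
\item erasing commutes with compressing $F'$ along a disk disjoint from $F''$.
\end{enumerate}

A \emph{path of marked surfaces} is a finite concatenation of the following deformations, each continuous in the varifold topology:
\begin{enumerate}[label=(\alph*)]
\item an isotopy;
\item pinching a tube onto its core arc, which is a compression, or the reverse of this;
\item shrinking homothetically to a point, and erasing, a part $F''$ that lies in a coordinate ball disjoint from the rest.
\end{enumerate}
Compression along $D$ is realized by such a path which is supported near $D$ and adds at most $3|D|$ to the area.

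\begin{lemma}\label{lift}
If a path of marked surfaces lies in an open set $\mathcal O$ of varifolds, the thin tubings of its two ends are joined in $\cS\cap\mathcal O$.
\end{lemma}
\begin{proof}
Two graphs describing the same splitting are related by isotopies and edge slides \cite[Proposition 3.4]{Sc}. In general position, ends of graphs on opposite sides of the surface never collide. These motions and the isotopies (a) can be followed by arbitrarily thin tubes, and a stabilization passes through the surface inside an arbitrarily small ball. In (b), the nearly pinched tube becomes one of the tubes of the tubing. In (c), the tubings before and after erasing differ by shrinking the handlebodies in $P$ onto their spines. Apart from thin tubes this happens inside the ball, so after scaling by $\lambda$ it requires area $O(\lambda^2)$.
\end{proof}

Suppose that a region of $F$ is an $I$-bundle over a closed surface. By (H4), after moving stabilizations elsewhere, its graph can be taken to be any one fiber. The reverse of (b) then joins the two adjacent sheets by a neck around that fiber. We call this \emph{opening a neck}.

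\subsection{Uniqueness of the reduction}
Let $T=\bigsqcup T_i$ be the closure of $T_{2\rho}(\Gamma)$, where $T_i$ is an $I$-bundle over the component $\Gamma_i$. Let $F$ be a marked surface in the interior of $T$. Call a region \emph{inner} if it lies in $T$. A \emph{move} is the absorption of an inner region, or a compression along a disk in $T$ whose boundary is essential in $F$.

Let $c(F)$ be the sum of $2g(S)-1$ over the components $S$ of positive genus. Moves lower the pair $(c(F),\text{number of components})$ lexicographically, so every sequence of moves ends. At the end there is no inner region. Hence $F\cap T_i$ is empty, or $T_i$ is a product and $F\cap T_i$ is a connected incompressible surface separating its ends. Such a surface is isotopic to $\Gamma_i$, by \cite{Wa2} or, for spheres, by Alexander's theorem. We thus reach a marked union of orientable components of $\Gamma$. The choice of the last isotopy does not matter, because the handlebodies can be pushed out of the collars in which it takes place.

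\begin{lemma}\label{unique}
The marked surface $J(F)$ so obtained does not depend on the moves. It is also unchanged by a compression in $T$ with inessential boundary.
\end{lemma}
\begin{proof}
We follow the pattern of Newman's diamond lemma. We induct on $c(F)$. For each value we prove the first assertion and then the second, each by induction on the number of components.

Call two first moves \emph{equivalent} if they lead to the same $J$. Moves that commute are equivalent, so it suffices to compare moves in a single $T_i$.

\emph{An absorption and a compression.} If the boundary of the disk is not on the boundary of the absorbed region, they commute by (E3). Otherwise, by (E1) and (E2), compressing and then absorbing the one or two resulting regions has the same effect as absorbing at once. So the moves are equivalent.

\emph{Two absorptions.} Non-adjacent regions $P,P'$ can be absorbed in either order. Suppose they are adjacent. If all neighbors of $P'$ are inner, then by (E2) absorbing all of these neighbors has the same effect as absorbing $P'$ and then the merged region. The same holds with the roles exchanged.

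There remains the case in which both $P$ and $P'$ have neighbors meeting $\partial T_i$. These neighbors have different colors, so $T_i$ is a product. The dual graph of $F\cap T_i$ in $T_i$ is a tree, and $P,P'$ are the two interior vertices of the path joining the ends. Any third move in $T_i$ is equivalent to both absorptions by the cases already treated. If there is no third move, $F\cap T_i$ consists of three parallel copies of $\Gamma_i$, and by (H4) we may take the graphs of $P$ and $P'$ to be fibers.

Absorbing $P$ then joins the handlebody of its outer neighbor, by a tube, to the handlebody $(\Gamma_i\setminus\text{disk})\times I$ in $P'$. Dual systems of $2g(\Gamma_i)$ loops in $\Gamma_i$, based at the two fibers, give vertical disks in $P$ and $P'$ which form $2g(\Gamma_i)$ destabilizing pairs. So absorbing $P$ merely stabilizes one outer splitting $2g(\Gamma_i)$ times. Absorbing $P'$ does the same on the other side, and the two markings agree.

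\emph{Two compressions.} If $T_i$ contains an inner region, both are equivalent to its absorption. Otherwise $T_i$ is a product and $S=F\cap T_i$ is connected and separates its ends. Disjoint disks are equivalent, by Lemma \ref{compress} and both assertions for smaller $c$. By the usual surgery on innermost circles and outermost arcs, two compressing disks on the same side are joined by a chain of successively disjoint ones. So we are done unless $S$ compresses to both sides and any two disks on opposite sides meet.

In that case compress $S$ as far as possible to each side, and let $Y$ be the union of the two compression bodies swept out. The surface $\partial Y$ is incompressible outside $Y$ by maximality, and inside $Y$ by Casson--Gordon \cite{CG}, since the splitting of $Y$ is strongly irreducible. So $\partial Y$ consists of spheres and copies of $\Gamma_i$. Filling in balls and collars, we see that $S$ is a Heegaard surface of $T_i$.

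By (H4), $S$ has disks $D,D'$ on opposite sides that meet in one point. By (H1) we can choose the graphs to miss both, and hence to miss a ball around $D\cup D'$. Either compression removes the trivial handle in this ball and leaves a stabilization, on one side or the other. Thus $D$ and $D'$ are equivalent, and the first assertion follows.

Finally let $D\subset T_i$ have inessential boundary. If $T_i$ contains an inner region, absorb it and use the first comparison above and induction. If not, and $F\cap T_i$ is compressible, it has an essential compressing disk disjoint from $D$, and we use Lemma \ref{compress} and induction. Otherwise $F\cap T_i$ is parallel to $\Gamma_i$ and $D$ is boundary parallel. Compressing and then absorbing the ball cut off gives back $F$.
\end{proof}

\subsection{Proof of item (1)}
Let $\Sigma\in\cN(\Gamma,\rho,\eta)$, with $\eta$ small in terms of $\rho$. By the coarea formula there is $s\in(\rho,2\rho)$ such that $\Sigma$ meets $\partial T_s(\Gamma)$ transversally in circles of total length less than $2\eta/\rho$. Each circle bounds a unique small disk in $\partial T_s(\Gamma)$, and these disks have total area $O(\eta^2/\rho^2)$. Compress along them, innermost first. We obtain $F^{\rm in}\sqcup F^{\rm out}$, lying inside and outside $T_s(\Gamma)$, and $|F^{\rm out}|\to0$ as $\eta\to0$.

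By Fubini's theorem, any two boundary components of a component of $M\setminus T_s(\Gamma)$ are joined in it by an arc missing $F^{\rm out}$. So they have the same color, and $F^{\rm out}$ can be erased without changing colors in $T_s(\Gamma)$. Define the reduction of $\Sigma$ to be $J(F^{\rm in})$.

If $s<s'$ are two such levels, cut along both. By Lemma \ref{compress} and (E1)--(E3), the marked surface $F^{\rm in}$ for $s$ is obtained from the one for $s'$ by compressions in $T$ and absorptions of inner regions. By Lemma \ref{unique} the reduction does not depend on $s$. A surface near $\Sigma$ admits the same $s$ and differs from $\Sigma$ by a small isotopy preserving $T_s(\Gamma)$. So the reduction is locally constant.

\subsection{Proof of item (2)}
By Lemma \ref{lift} it suffices to find a path of marked surfaces from $\Sigma$ to its reduction with the stated area bounds. The compressions just made have a cost that tends to zero with $\eta$.

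\medskip\noindent\textbf{Step 1: Removing the outer part.}
Push $F^{\rm out}$ out of $T_{3\rho}(\Gamma)$ by a fixed flow. Take a triangulation of $M$ of mesh less than $\rho/2$. Averaging over a fixed finite dimensional family of small perturbations of it, we may assume that $F^{\rm out}$ misses the edges and meets the faces transversally in circles of total length at most $C|F^{\rm out}|$. Compress along the disks that these circles bound in the faces. What remains lies in tetrahedra disjoint from $T$, and we remove it by (c). The area of the outer part tends to zero with $\eta$ throughout. By (E1) and (E2) we arrive at the marked surface $F^{\rm in}$.

\medskip\noindent\textbf{Step 2: A path that controls one fiber.}
For a surface $F\subset T$ let $\#_F(x)$ be the number of its points over $x\in\Gamma$. Choose a regular value $x_i\in\Gamma_i$ of the projection of $F^{\rm in}$ at which this number is least. Call the number $m_i$, and let $\ell_i$ be the fiber over $x_i$. We construct a path in $T$ from $F^{\rm in}$ to $J(F^{\rm in})$ along which $\#_F\le m_i$ almost everywhere on some fixed disk $D_i$ about $x_i$.

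Suppose the current surface $F$ meets $\ell_i$ transversally in $m$ points. Over a small disk $D$ about $x_i$ it consists of $m$ graphs. As in \cite{FH}, cut $\Gamma_i\setminus D$ into a disk along arcs, and consider the vertical rectangles over these arcs. Compress away the circles in which $F$ meets the rectangles.

If an arc of intersection has both ends on the same vertical side, an outermost such arc cuts off a half-disk. Pushing $F$ across this half-disk and past $\ell_i$ lowers $m$ by two, through a single tangency.

Otherwise all the arcs can be made horizontal. Then $F$ meets the boundary of the remaining ball in $m$ parallel circles. Compress just inside this boundary along the disks they bound, and remove the closed components left in the ball by (c). Now $F\cap T_i$ consists of $m$ local graphs. If $m\ge2$, two consecutive ones bound an $I$-bundle region, and opening a neck around $\ell_i$ lowers $m$ by two.

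Repeating this, we reach $\Gamma_i$ or the empty set in each $T_i$. By Lemma \ref{unique} the final marked surface is $J(F^{\rm in})$. There are finitely many stages, so the disks $D_i$ exist.

\medskip\noindent\textbf{Step 3: Spreading the fiber.}
Let $|\cdot|_0$ be area in the local product metric on $T$. It differs from $|\cdot|$ by a factor $1+O(\rho)$. For a diffeomorphism $h$ of $\Gamma$ isotopic to the identity, with Jacobian $f$, put $\Psi_{h,\lambda}(x,z)=(h(x),\lambda z)$. Then
\begin{equation}\label{spread}
|\Psi_{h,\lambda}(F)|_0\le\int_\Gamma\#_F\,f+C_h\lambda|F|_0.
\end{equation}
Choose $f>0$ with average $1$ on each $\Gamma_i$ and very small outside the $D_i$. Along the path of Step 2, the integral in \eqref{spread} then exceeds
\[
\sum m_i|\Gamma_i|\le\int_\Gamma\#_{F^{\rm in}}\le|F^{\rm in}|_0
\]
by as little as we please. By Moser's theorem \cite{Mo} there is an isotopy $h_t$, starting at the identity, with Jacobians $(1-t)+tf$. Now fix $\lambda$ very small.

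First squeeze $F^{\rm in}$ vertically by the factor $\lambda$; this does not increase $|\cdot|_0$. Then follow $\Psi_{h_t,\lambda}(F^{\rm in})$. Finally follow the image under $\Psi_{h_1,\lambda}$ of the path of Step 2. By \eqref{spread}, which is linear in $f$, the product area never exceeds $|F^{\rm in}|_0+\epsilon/4$. The path ends at $J(F^{\rm in})$, since $\Psi_{h_1,\lambda}$ is isotopic to the identity through maps preserving $\Gamma$. Taking $\rho$ and then $\eta$ small completes the proof of Proposition \ref{red}.\qed

\section{Trapped Surfaces}\label{trapped}
\subsection{Set up}
If some member of $K_0$ has all multiplicities equal to one, Theorem \ref{known} gives case (i) of Theorem \ref{main}. \emph{From now on we assume that there is no such member.} By \eqref{ketover} and compactness for bounded area and genus, every $V\in K$ is then a smooth embedded minimal surface with some multiplicity at least two. Let $4\epsilon_0>0$ be a lower bound for the areas of closed minimal surfaces in $M$. Then
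\begin{equation}\label{gap}
|\spt V|\le W-4\epsilon_0\qquad\text{for }V\in K.
\end{equation}

\begin{lemma}\label{R}
There are $r_0,\rho_0,\eta_0>0$ and a locally constant map $R$ from $\cU=\{\Sigma\in\cS:\bF(\Sigma,K)<r_0\}$ to the set of path components of $\cS_{<W}$ with the following properties. If $V\in K$ and $\bF(\Sigma,V)<r_0$, then $\Sigma$ lies in $\cN_V:=\cN(\spt V,\rho_0,\eta_0)$, and for any $\Sigma'$ joined to $\Sigma$ in $\cN_V$:
\begin{enumerate}
\item if $|\Sigma'|\le W-\epsilon_0$, then $\Sigma'\in R(\Sigma)$;
\item if $\bF(\Sigma',V)<r_0$, then $R(\Sigma')=R(\Sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $V_b\in K$ apply Proposition \ref{red} with $\epsilon=\epsilon_0$ to obtain $\cN_b=\cN(\spt V_b,\rho_b,\eta_b)$. By \eqref{gap} and Lemma \ref{lift}, the thin tubings of the reduction of $\Sigma\in\cN_b$ lie in a single component $R_b(\Sigma)$ of $\cS_{<W}$. The map $R_b$ is locally constant, and $\Sigma\in R_b(\Sigma)$ when $|\Sigma|\le W-\epsilon_0$.

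By monotonicity, supports vary continuously on $K$. So finitely many of the $V_b$ have compact neighborhoods $K_b$ that cover $K$ and on which $\spt V\subset T_{\rho_b/2}(\spt V_b)$. With $\rho_0=\min\rho_b/2$ and $\eta_0=\min\eta_b$ we have $\cN_V\subset\cN_b$ for $V\in K_b$.

If $V\in K_b\cap K_c$ and $\Sigma$ is close enough to $V$, Proposition \ref{red} for $\spt V$ joins $\Sigma$ in $\cN_V$ to a surface of area at most $W-\epsilon_0$. Hence $R_b(\Sigma)=R_c(\Sigma)$. By compactness, for small $r_0$ we may consistently set $R=R_b$ within distance $r_0$ of $K_b$.
\end{proof}

\begin{defn}
A surface $\Sigma\in\cU$ is \emph{trapped} if $|\Sigma|<W$ and $\Sigma\notin R(\Sigma)$. A marked surface is trapped if its thin tubings are.
\end{defn}

Being trapped is preserved along paths in $\cU\cap\cS_{<W}$. By Lemma \ref{R} it also passes from one end to the other of a path in $\cN_V\cap\cS_{<W}$ whose ends are within $r_0$ of $V$.

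For a trapped $\Sigma$ within $r_0$ of $V\in K$, let $\cC(\Sigma,V)$ be the varifold closure of the path component of $\Sigma$ in $\cN_V\cap\cS_{<W}$. Lemma \ref{R} gives:
\begin{enumerate}[label=(T\arabic*)]
\item Every member of $\cC(\Sigma,V)$ has mass at least $W-\epsilon_0$.
\end{enumerate}
Combining this with \eqref{gap} and Proposition \ref{red} for $\epsilon<\min(\delta/2,\eta_0)$, we get:
\begin{enumerate}[label=(T\arabic*),start=2]
\item Given $V$ and $\delta>0$, there are $\rho,\eta>0$, independent of $\Sigma$, such that no member of $\cC(\Sigma,V)$ has total mass at most $W-\delta$ and mass less than $\eta$ outside $T_\rho(\spt V)$.
\end{enumerate}

\subsection{Replacing a trapped surface by a stack}
The weights $\psi_j$ in the next lemma will later be used to hold the sheets in place.

\begin{lemma}\label{stack}
Let trapped surfaces $\Sigma_j$ converge to $V\in K$. Let $\psi_j\ge0$ be smooth functions on $M$, bounded in $C^2$, with $\int_{\Sigma_j}(1+\psi_j)<W$. Then for large $j$ there is a trapped marked surface $F_j$ such that:
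\begin{enumerate}
\item $F_j$ is an embedded stack over $V$ whose sheets tend to $0$ in $C^1$;
\item its thin tubings are joined to $\Sigma_j$ in $\cS_{<W}$;
\item $\int_{F_j}(1+\psi_j)\le\int_{\Sigma_j}(1+\psi_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $V=\sum n_i\Gamma_i$, $\Gamma=\spt V$, $T_s=T_s(\Gamma)$ and $\cC=\cC(\Sigma_j,V)$. Since $\int_{\Sigma_j}\psi_j\to0$, we have $\sup_\Gamma\psi_j\to0$. Choose $\rho=\rho_j\to0$ so slowly that $\sup_\Gamma\psi_j\le\rho^2$ and $|\Sigma_j\setminus T_{\rho/4}|=o(\rho^2)$. As $\psi_j\ge0$ has bounded Hessian, $|\nabla\psi_j|\le C\rho$ on $T_\rho$.

Multiplying the metric by a function multiplies the area element by that function. Apply Lemma \ref{msy} in $M\setminus\overline{T_{\rho/4}}$, with the weight $1+\psi_j$ and with $\theta$ very small. The limit $Z_0$ lies in $\cC$. In that open set it is minimal and has area $o(\rho^2)$, so by monotonicity $Z_0$ is supported in $T_{\rho/2}$.

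Fix a smooth nondecreasing function $\xi$ which vanishes on $[0,1/2]$, is constant on $[2,\infty)$, and has $\xi'(1)=1$. Put
\[
w=1+\psi_j+\Lambda\rho^2\xi(\operatorname{dist}(\cdot,\Gamma)/\rho).
\]
The mean curvature of $\partial T_\rho$ is $O(\rho)$. So for a large $\Lambda$ independent of $j$, $\partial T_\rho$ is strictly mean convex for the weight $w$. The weights $w$ are bounded in $C^2$, and $w=1+\psi_j$ on $\spt Z_0$.

Consider the members of $\cC$ that are supported in $\overline{T_\rho}$ and whose $w$-mass in each component of $\overline{T_\rho}$ is at most that of $Z_0$. They form a compact set. Let $Z$ have least $w$-mass among them. This mass is less than $W$, so small deformations of $Z$ within $\overline{T_\rho}$ stay in $\cC$. A deformation in one component that lowers the mass respects the constraints. Hence $Z$ minimizes to first order in $\overline{T_\rho}$. By the maximum principle its support misses $\partial T_\rho$, and $Z$ is stationary and stable for $w$.

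Take surfaces converging to $Z$ from the path component defining $\cC$. For each small $\epsilon$ they are eventually $\epsilon$-almost minimizing for $w$ in each component of $T_\rho$, since otherwise we would obtain a competitor of smaller mass. The same is true away from $\spt Z$, where their area tends to zero. By Theorem \ref{known}, $Z$ is a smooth embedded surface with integer multiplicities.

By the curvature estimate, $\spt Z$ has curvature bounded independently of $j$. As it lies in $T_\rho$, it is a union of local graphs over $\Gamma$ that tend to $0$ in $C^1$. By the constraints it covers $\Gamma_i$ at most $n_i$ times.

Now apply Proposition \ref{red} to $\spt Z$ with $\epsilon<\min(W-|Z|,\eta_0)$. We obtain a marked union $F_j$ of orientable components of $\spt Z$ whose thin tubings are joined to $\Sigma_j$ in $\cN_V\cap\cS_{<W}$. By (T1), $|F_j|\ge W-\epsilon_0$. Since $|\Gamma_i|\ge4\epsilon_0$, the surface $F_j$ covers each $\Gamma_i$ exactly $n_i$ times. So it is an embedded stack, and it is trapped.
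\end{proof}

In particular, a limit in $K$ of trapped surfaces has even multiplicity on its non-orientable components.

\subsection{No touching}
\begin{lemma}[No Touching]\label{touch}
For $V\in K$ there is $\sigma>0$ with the following property. Let $u(s)$, $0\le s\le1$, be a path of stacks over $V$ with $C^1$ norm at most $\sigma$ and area less than $W$. If $u(0)$ is a trapped marked surface, then every $u(s)$ is embedded.
\end{lemma}
\begin{proof}
Fix a radius $r_1$ on which $\spt V$ and $M$ are nearly flat. Let $\sigma\le1/14$ be small; in particular let it be smaller than the $\rho$ given by (T2) for $\delta=r_1^2$.

Suppose the lemma fails. At the first bad time two adjacent local graphs touch over some point $x$. Just before, the stack is a marked surface $F$, reached from $u(0)$ by an isotopy, in which these graphs are at an arbitrarily small distance $h$ over $x$.

Open a neck over $x$ and widen it. At radius $r\le r_1$ this removes two disks of total area at least $3r^2$, and adds a vertical annulus of area at most $7r(h+2\sigma r)$. After rounding corners the area is at most
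\[
|F|+7rh-2r^2\le\max_sA(u(s))+7h^2 .
\]
For small $h$ this is less than $W$, and at $r=r_1$ the area is at most $W-r_1^2$. By Lemma \ref{lift} this contradicts (T2).
\end{proof}

\begin{lemma}\label{stable}
If $V=\sum n_i\Gamma_i\in K$ is a limit of trapped surfaces, then $Q\ge0$ on every $\hat\Gamma_i$, and $Q$ has a kernel whenever $n_i\ge2$.
\end{lemma}
\begin{proof}
Take the stacks $F_j$ of Lemma \ref{stack} with $\psi_j=0$. Suppose $Q(\varphi)<0$ on $\hat\Gamma_i$. Using a logarithmic cutoff, as in \cite{KMN}, we may assume that $\varphi$ vanishes over some point of $\Gamma_i$. Scale $\varphi$ to be small and add $s\varphi$ to all sheets over $\Gamma_i$. By \eqref{hess} the area is uniformly concave in $s\in[-1,1]$. So in one of the two directions it decreases monotonically, by an amount independent of $j$.

For large $j$ we can then move these sheets linearly to $\pm\varphi$, and all other sheets to $0$, keeping the area below $W$. The final stack is not embedded, because some multiplicity of $V$ is at least two. (If the only such component is a non-orientable $\Gamma_i$ with $n_i=2$, its sheet touches itself where $\varphi$ vanishes.) This contradicts Lemma \ref{touch}.

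If $Q$ is positive definite on $\hat\Gamma_i$, then $A$ is convex near its critical point $0$. Scaling the sheets over $\Gamma_i$ to $0$ does not increase area, so $n_i=1$ by Lemma \ref{touch}.
\end{proof}

Stability has the following consequence. Suppose $Q\ge0$ on $\hat\Gamma$, and fix $\kappa,c>0$. If $u,u'$ are sufficiently small in $C^1$, then for every $E\subset\hat\Gamma$ of area at least $c$ and every $t\in[0,1]$,
\begin{equation}\label{convex}
A((1-t)u+tu')\le(1-t)A(u)+tA(u')+\kappa\,t(1-t)\int_E(u-u')^2 .
\end{equation}
Indeed, $Q$ is coercive on the orthogonal complement of the first eigenfunction, and that eigenfunction is positive. So $\|\varphi\|^2_{H^1}\le C(Q(\varphi)+\int_E\varphi^2)$, with $C$ depending only on $\Gamma$ and $c$. Now \eqref{hess} gives $A''[\varphi,\varphi]\ge-2\kappa\int_E\varphi^2$ along the segment.

\subsection{Replacements in a ball}
Let $\Gamma$ be a component of $V\in K$. Call a ball $B$ centered on $\Gamma$ \emph{small} if its concentric double $2B$ lies in the set $B'$ of Lemma \ref{field}, where the vector field $X$ is supported in $T_{\rho_0}(\Gamma)$ and away from the other components of $V$.

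\begin{lemma}\label{window}
Let trapped surfaces $\Sigma_j$ converge to $V$, and let $B$ be small. Let $Z_j$ be obtained from $\Sigma_j$ by Lemma \ref{msy} in $B$, with $\theta<W-|\Sigma_j|$. Then $Z_j\to V$, smoothly on compact subsets of $B$.
\end{lemma}
\begin{proof}
Let $Z$ be any limit of members of $\cC(\Sigma_j,V)$ that agrees with $V$ outside $\overline{2B}$. We claim that $|Z|=W$. The flow of $X$ does not increase the mass of $Z$, and moves its support arbitrarily close to $\spt V$. If $|Z|<W$, applying this flow to surfaces approximating $Z$ contradicts (T2).

Such a $Z$ is stationary in $2B$. Otherwise some flow supported in $2B$ would decrease, for a fixed time, the area of all surfaces near $Z$. This would give another such limit with mass less than $W$.

Now let $Z$ be a subsequential limit of the $Z_j$. It equals $V$ outside $\overline B$, so it is stationary in $M$. Testing with $X$ shows that $\spt Z\subset\spt V$, and the constancy theorem gives $Z=V$. Smooth convergence follows from the curvature estimate.
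\end{proof}

Choose Fermi coordinates $(x,z)$ and a disk $D\subset\Gamma\cap\frac12B$. Near $\overline D$, the surface $Z_j$ consists of graphs $v_1\le\dots\le v_n$, any two disjoint or equal, where $n$ is the multiplicity of $\Gamma$. With a fixed cutoff $\zeta$ equal to $1$ near $\overline D$, define the \emph{weight of the replacement} by
\begin{equation}\label{weight}
\psi=\zeta\cdot\Big(\sum_{l=1}^n(z-v_l(x))^{-2}\Big)^{-1}.
\end{equation}
It is smooth and vanishes on the graphs. Where $\zeta=1$ it is at least $\frac1n\min_l(z-v_l)^2$.

The weights are bounded in $C^2$ independently of the gaps between the graphs. Indeed, where $|y_1|$ is the least of the $|y_l|$, the function $(\sum y_l^{-2})^{-1}$ equals $y_1^2\big(1+\sum_{l\ge2}y_1^2/y_l^2\big)^{-1}$. Each differentiation of this expression costs at most a factor $C/|y_1|$.

\section{Proof of Theorem \ref{main}}\label{last}
We keep the assumption of Section \ref{trapped}, and let $\gamma_j$ be given by Lemma \ref{tight}.

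\medskip\noindent\textbf{Step 1: Paths of trapped surfaces.}
There is $\delta_0>0$ such that, for large $j$, slices at distance at least $r_0/2$ from $K$ have area at most $W-\delta_0$. Consider the maximal intervals on which $\bF(\gamma_j(t),K)<r_0/2$. Finitely many of them contain all the times at which $|\gamma_j(t)|\ge W$.

The two ends of such an interval have the same value of $R$. If neither is trapped, they are joined in $\cS_{<W}$. By Lemma \ref{ends} this cannot hold for all the intervals. So, possibly after reversing time, $\gamma_j$ has a subpath $\beta_j:[0,1]\to\cU$ with
\[
|\beta_j(0)|\le W-\delta_0,\qquad|\beta_j(1)|=W,\qquad\beta_j(t)\text{ trapped for }t<1.
\]

For a large integer $p$, let $\beta_j^p$ be the part of $\beta_j$ after the last time at which its area is $W-1/p$. Along a subsequence in $j$, the image of $\beta_j^p$ converges for every $p$ to a compact connected set $L_p$ of varifolds. These sets decrease with $p$. Their intersection $L$ is compact and connected, lies in $K$, and contains all limits of the $\beta_j(1)$.

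Each member of $L$ is a limit of trapped slices of the $\gamma_j$. By Lemma \ref{stable} and the curvature estimate, convergence within $L$ is smooth, sheet by sheet.

\medskip\noindent\textbf{Step 2: Rigid components.}
Fix $V_0\in L$ and a component $\Gamma$ of multiplicity at least two. By Lemma \ref{stable} the kernel of $Q$ on $\hat\Gamma$ is spanned by a positive function. The implicit function theorem gives a smooth curve of sheets $w_t$, with $w_0=0$ and $\partial_tw_t>0$, that contains every minimal sheet near $0$. In the non-orientable case $w_{-t}=w_t^*$.

Call $\Gamma$ \emph{rigid} if there are arbitrarily small $t$ of both signs for which $w_t$ is not minimal. If $\Gamma$ is not rigid then, after possibly reversing the normal, the $w_t$ with $0<t\le t_0$ are disjoint embedded orientable minimal surfaces. They are stable and have area $|\hat\Gamma|$.

Suppose $\Gamma$ is rigid, and take small $t_-<0<t_+$ for which $w_{t_\pm}$ are not minimal, with $t_-=-t_+$ in the non-orientable case. The number of sheets of $V\in L$ of the form $w_t$ with $t_-<t<t_+$ is locally constant on $L$, hence constant. Letting $t_\pm\to0$, we see that all these sheets equal $w_0$. So $\Gamma$ has the same multiplicity in every $V\in L$. By compactness, the other components of these varifolds stay a fixed distance from $\Gamma$.

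Let $V'$ be the part of $V_0$ carried by its rigid components of multiplicity at least two. Let $m$ be the number of sheets in a stack over $V'$. In Steps 3--5 we show that
\begin{equation}\label{m}
m\le1 .
\end{equation}

\medskip\noindent\textbf{Step 3: From trapped surfaces to stacks.}
Suppose $m\ge2$. On each component of $V'$ fix two small balls with disjoint closures, one called even and one odd. They are small for every $V\in L$. We take replacements in them alternately, in the spirit of \cite{K}.

Put $\delta=1/p$; below, $o(1)$ refers to $p\to\infty$. Choose $j$ large in terms of $p$, and stop $\beta_j^p$ just before its end. The resulting compact path of trapped surfaces stays within $o(1)$ of $L$, starts with area $W-\delta$, and ends as close to $L$ as we wish.

Nearby surfaces of the path are small normal graphs over one another. Splitting each graph function in two with a cutoff, we replace the path by a finite sequence of trapped surfaces $\Sigma^0,\dots,\Sigma^q$, with the same ends, such that $\Sigma^{i-1}$ and $\Sigma^i$ agree in the balls with the parity of $i$. Fix $\theta<\frac12\min_i(W-|\Sigma^i|)$. In these balls choose \emph{one} replacement, by Lemma \ref{msy}, for both surfaces. Let $\psi^i$ be the sum of its weights \eqref{weight}, and put $\psi^0=\psi^{q+1}=0$.

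For each $i$, follow the minimizing isotopies for $\Sigma^i$ in the balls of both parities. As the weights vanish on the replacements, we reach a surface on which the integral of $1+\psi^i+\psi^{i+1}$ exceeds $|\Sigma^i|$ by as little as we like. By Lemma \ref{window} this surface is close to $L$, and so it is trapped. Lemma \ref{stack} replaces it by a trapped stack $F^i$ with
\begin{equation}\label{Fi}
\int_{F^i}(1+\psi^i+\psi^{i+1})<W,\qquad|F^0|\le W-\delta/2 .
\end{equation}
Since $L$ is compact and convergence in $L$ is smooth, Lemmas \ref{stack}, \ref{touch} and \ref{window} apply uniformly in $i$.

Let $u^i$ be the part of $F^i$ over $V'$. Then $\|u^i\|_{C^1}=o(1)$, and by the choice of the endpoint we may assume $\|u^q\|_{C^1}=o(\delta)$. Choose $i_*$ for which the rest of $F^i$ has least area $b$, and put $\Theta=W-b$. Then
\begin{equation}\label{budget}
A(u^i)+\int_{F^i}(\psi^i+\psi^{i+1})<\Theta,\qquad A(u^0)\le\Theta-\delta/2 .
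\end{equation}

\medskip\noindent\textbf{Step 4: The segment from $u^{i-1}$ to $u^i$ has area less than $\Theta$.}
Let $F$ be $F^{i-1}$ or $F^i$. Fix a component $\Gamma$ of $V'$, of multiplicity $n$. Let $D$ and $v_1\le\dots\le v_n$ be the disk and the graphs defining $\psi^i$ there. Let $f_1<\dots<f_n$ be the graphs of $F$ over $D$, and put $d_F=\sum_k\min_l(f_k-v_l)^2$. Then
\begin{equation}\label{pin}
\int_Dd_F\le C\int_F\psi^i .
\end{equation}

At each point of $D$, send $k$ to the least $l$ that minimizes $|f_k-v_l|$. This map is nondecreasing. So either it is the identity, or two consecutive indices have the same image, and then $(f_{k+1}-f_k)^2\le2d_F$. We claim that it is the identity on a set $E_F$ of area greater than $2|D|/3$.

If not, the second alternative holds for one $k$ on a set $E$ of area at least $|D|/3n$. The graphs $f_k,f_{k+1}$ are restrictions of two sheets, which in the non-orientable case may be starred. Move the one of larger area linearly to the other. By \eqref{convex} and \eqref{pin}, with $\kappa$ small, the area rises by at most $\int_F\psi^i$. By \eqref{Fi} it stays below $W$. Two local graphs meet on the way, contradicting Lemma \ref{touch}. This proves the claim.

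Now write $F=F^{i-1}$ and $F'=F^i$, with graphs $f_k$ and $f'_k$. The set $E_F\cap E_{F'}$ has area at least $|D|/3$, and on it $\sum_k(f_k-f_k')^2\le2d_F+2d_{F'}$. Apply \eqref{convex} to each sheet and use \eqref{pin}. For small $\kappa$ we obtain
\[
A((1-t)u^{i-1}+tu^i)\le(1-t)\Big(A(u^{i-1})+\int_{F}\psi^i\Big)+t\Big(A(u^i)+\int_{F'}\psi^i\Big).
\]
By \eqref{budget} the right side is less than $\Theta$.

\medskip\noindent\textbf{Step 5: Holding one sheet still.}
By Step 4 there is a path $u(s)=(u_1(s),\dots,u_m(s))$ through $u^0,\dots,u^q$ with area less than $\Theta$. Let $\mu_k$ be the least value of $A(u_k(s))$, attained at $s_k$. Let $a_k$ be the area of the zero sheet over the same component. By \eqref{budget},
\[
\sum_k\mu_k\le\Theta-\delta/2,\qquad\sum_ka_k\le\Theta+o(\delta).
\]
Choose $k$ for which $a_k-\mu_k$ is largest. Then
\begin{equation}\label{slack}
\mu_k+\sum_{l\ne k}a_l\le\frac1m\sum_l\mu_l+\frac{m-1}m\sum_la_l\le\Theta-\frac{\delta}{2m}+o(\delta).
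\end{equation}

Start from $F^{i_*}$ and keep its part away from $V'$ fixed. Follow $u(s)$ from $u^{i_*}$ to $u(s_k)$. Hold the $k$-th sheet there, and let the others continue to the end of the path. The area over $V'$ stays below $\Theta$ by the choice of $s_k$. Then scale the other sheets to $0$, which \eqref{slack} allows.

The resulting stack is not embedded if a zero sheet lies over a non-orientable component, or if two zero sheets lie over the same component. Since every component of $V'$ has multiplicity at least two, one of these occurs unless $V'$ is a single orientable surface with $m=2$.

In that case let $l$ be the other index, so that $\mu_k\le\mu_l$. Move the $l$-th sheet linearly from $0$ to $u_k^q$, again using \eqref{slack}. Then move it backwards along the path $u_k(s)$ until $s=s_k$. The area over $V'$ is
\[
A(u_k(s))+\mu_k\le A(u_k(s))+A(u_l(s))<\Theta,
\]
and at the end the two sheets coincide.

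In every case the total area stays below $\Theta+b=W$, and we contradict Lemma \ref{touch}. This proves \eqref{m}.

\medskip\noindent\textbf{Step 6: The min-max sequence.}
By \eqref{m}, either $V'=0$, or $V'=2\Gamma_1$ with $\Gamma_1$ non-orientable. Take trapped slices $\gamma_j(t_j)\to V_0$, and apply Lemma \ref{stack} with $\psi_j=0$ to obtain stacks $F_j$.

Over each non-rigid component of multiplicity at least two, choose small parameters $0<s_1<s_2<\cdots$, one for each sheet. Move the sheets of $F_j$ linearly to $w_{s_1/j},w_{s_2/j},\dots$, and then through the minimal surfaces $w_t$ to $w_{s_1},w_{s_2},\dots$. The sheets stay ordered, so this is an isotopy, and the area is $W+o(1)$ along it.

The resulting marked surfaces $F_j'$ converge to a minimal surface $\sum n_i\Gamma_i$ of mass $W$. It satisfies (i) if $V'=0$. Otherwise it satisfies (ii), by Lemma \ref{stable}.

By Lemma \ref{lift}, suitable thin tubings $\Sigma_j$ of $F'_j$ have the same limit and are joined to $\gamma_j(t_j)$ through areas at most $W+o(1)$. Insert this isotopy, followed by its reverse, into $\gamma_j$ during a very short time interval. The new sweepouts form a minimizing sequence, so $\Sigma_j$ is a min-max sequence. Pinching the tubes next to $F'_j$ and discarding the pieces cut off leaves $F'_j$. So $\Sigma_j$ degenerates by neck-pinches.

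\medskip\noindent\textbf{Step 7: The genus.}
Let $G$ be the graph obtained from the union of $F'_j$ and the graphs of its marking by collapsing each component $S$ of $F_j'$ to a point. The tubing has genus
\[
g=\sum_Sg(S)+b_1(G).
\]
This gives \eqref{genus} in case (i).

In case (ii), the component covering $\Gamma_1$ has genus $g(\Gamma_1)-1$ and bounds a twisted $I$-bundle region. This region is not a handlebody. Its graph therefore contributes a cycle to $G$, so $b_1(G)\ge1$. Again \eqref{genus} follows. This completes the proof of Theorem \ref{main}.\qed

\section{Appendix A}
We prove two elementary facts used above. The first lets us work with paths in $\cS$ in place of sweepouts.

\begin{lemma}\label{ends}
For any sweepout $\gamma$, the slices near $t=0$ and the slices near $t=1$ lie in different path components of $\cS_{<W}$.
\end{lemma}
\begin{proof}
Suppose not. There is a smooth homotopy $\chi_s$, $0\le s\le1$, starting at the identity and consisting of diffeomorphisms for $s<1$, such that $\chi_1$ maps a neighborhood $O$ of the graph $\gamma(1)$ into $\gamma(1)$. To obtain it, collapse balls about the vertices and then tubes about the edges. Let $C$ bound the factor by which the $\chi_s$ stretch area. Choose $b$ so close to $1$ that $C|\gamma(b)|<W$ and the thin handlebody bounded by $\gamma(b)$ lies in $O$.

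By isotopy extension there are diffeomorphisms $\phi_t$, $0\le t\le b$, with $|\phi_t(H_t)|<W$ and with $\phi_b(H_b)=\gamma(b)$ as colored surfaces. The surfaces $\phi_b(H_t)$, $t\ge b$, lie in $O$ and have bounded area. So their images under $\chi_s$ have area less than $W$ for $s$ close to $1$. Switching on $\chi$ during a very short interval after $b$, we obtain a sweepout of maximal area less than $W$. This is impossible.
\end{proof}

The second is a local version of the squeezing map of Marques--Neves \cite{MN}.

\begin{lemma}\label{field}
Let $x$ be a point of an embedded minimal surface $\Gamma$. There are a vector field $X$, vanishing on $\Gamma$ and supported arbitrarily close to $x$, and a compact neighborhood $B'$ of $x$, with the following properties. The forward flow of $X$ maps $B'$ into itself and contracts it to $\Gamma$. Moreover $\dv_\Pi X<0$ for every $2$-plane $\Pi$ at a point of $B'\setminus\Gamma$.
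\end{lemma}
\begin{proof}
Let $\mathcal L$ be the Jacobi operator of $\Gamma$. On a small disk about $x$ there is $\varphi>0$ with $\mathcal L\varphi<0$. The graphs of $t\varphi$ are the level sets of a function $t$ near $x$. Their unit normal $\nu=\nabla t/|\nabla t|$ satisfies $\dv\nu=-t\mathcal L\varphi+O(t^2)$.

Put $X=-t\nabla t/|\nabla t|^2$. Suppose the normal of $\Pi$ makes an angle $\alpha$ with $\nu$. Then
\[
\dv_\Pi X=-\frac{t\,\dv\nu}{|\nabla t|}-(1+O(t))\sin^2\alpha .
\]
The terms in $\sin\alpha\cos\alpha$ cancel because $\nabla_\nu\nu$ is the tangential gradient of $\log|\nabla t|$. The right side is negative for small $t\neq0$.

The flow of $X$ for time $s$ multiplies $t$ by $e^{-s}$ along the orthogonal trajectories of the level sets. Let $B'$ be a short flow box about $x$, and cut $X$ off outside it.
\end{proof}

\end{document}
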